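# Measure-preserving actions without a model companion: products and Kazhdan groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the first countable groups whose probability measure-preserving actions have no model companion. They include every product of two nonamenable groups, and every infinite Kazhdan group that is linear, hyperbolic, or of finite virtual cohomological dimension. We also prove that existence of the model companion is a measure equivalence invariant. In particular, it fails for all lattices in semisimple Lie groups of higher rank.

## 1. Introduction

Call a countable group Γ *companionable* if the theory of its probability measure-preserving (p.m.p.) actions has a model companion. This means that the existentially closed actions of Γ form an axiomatizable class.

Berenstein and Henson proved that ℤ, and later every amenable group, is companionable (see [GST, §1]). Berenstein, Henson and Ibarlucía [BHI] proved this for free groups. The best previous result, due to Goldbring, Seward and Tucker-Drob [GST], covers all approximately treeable groups. Their motivating question is which groups are companionable, and they point out that no group was known to fail. Ibarlucía [Ib] still records the problem as open in 2026.

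We show that failure is widespread and has two different sources.

**Theorem A.** *If Γ₁ and Γ₂ are nonamenable, then Γ₁×Γ₂ is not companionable. In particular, F₂×F₂ is not companionable.*

Throughout, 𝕂 is the field with two elements.

**Theorem B.** *Let Γ be a companionable group with Kazhdan's property (T). Then:*

1. *Γ is of type $FP_\infty$ over 𝕂.*
2. *$H^k(\Gamma,\mathbb K[X])=0$ for every $k\ge0$ and every Γ-set $X$ without finite orbits.*
3. *Whenever Γ acts cellularly on a finite-dimensional contractible CW complex, some cell has a finite orbit.*

*Consequently, no infinite Kazhdan group in Kropholler's class $\mathbf H\mathfrak F$ is companionable.*

Here $\mathbf H\mathfrak F$ is the smallest class that contains the finite groups, and contains every group acting cellularly on a finite-dimensional contractible CW complex with cell stabilizers in the class. It includes all countable linear groups, all hyperbolic groups, and all groups of finite virtual cohomological dimension; see [Kr].

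A group Λ *measure embeds* into Γ if the two groups have commuting free measure-preserving actions on a nonzero standard σ-finite measure space, both actions have Borel fundamental domains, and the domain for Γ has finite measure. If both domains have finite measure, the groups are *measure equivalent*.

**Theorem C.** *A group that measure embeds into a companionable group is companionable. In particular, companionability is a measure equivalence invariant.*

**Corollary D.**

1. *A product Γ₁×Γ₂ is companionable if and only if both factors are companionable and at least one is amenable.*
2. *Companionability is preserved neither by extensions nor by quotients.*
3. *Let $G$ be a noncompact connected semisimple Lie group with finite center. If $G$ has a companionable lattice, then it has exactly one noncompact simple factor, which is locally isomorphic to $SO(n,1)$ or $SU(n,1)$.*
4. *The groups $SL_n(\mathbb Z)$ and $\mathrm{Aut}(F_n)$ for $n\ge3$, and the mapping class groups of closed orientable surfaces of genus at least two, are not companionable.*

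Part 2 settles the closure problems raised in [GST, §§5.3–5.4]. We do not obtain a complete characterization. It remains open whether every companionable group is approximately treeable, and whether an infinite Kazhdan group outside $\mathbf H\mathfrak F$ can be companionable.

**Method and related work.** Companionability implies that a sparse invariant random cocycle of degree at least two has a sparse invariant primitive. For F₂×F₂ we contradict this by a spectral argument, using an area law in the sense of lattice gauge theory. For Kazhdan groups we show that it makes cohomology vanishing propagate from degree one to all degrees.

The use of nearly trivial 2-cocycles as an obstruction comes from [NPS, ISW]. In [ISW] it is applied to lifting properties of group C\*-algebras. Failure of the local lifting property for F₂×F₂ was recently proved in [Ro, Io, Ma]; we do not use these results. Inequality (4.1) below is a measurable form of the small-set expansion in [KKL]. Its derivation by ultraproducts follows a pattern familiar from higher property (T) [BS]. Theorem B(1) is analogous to the Eklof–Sabbagh theorem relating model companions of modules to coherence [ES].

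## 2. A stability lemma

All measure spaces are standard. For a compact metrizable space $A$, let $M_\Gamma(A)$ be the space of shift-invariant probability measures on $A^\Gamma$, with the weak\* topology. We use the following results.

**Theorem ([GST, §§5.3–5.5]).** *A group Γ is companionable if and only if the marginal map $M_\Gamma(A\times B)\to M_\Gamma(A)$ is open for all finite sets $A,B$. Subgroups of companionable groups are companionable. A group with a companionable normal subgroup and amenable quotient is companionable.*

No further model theory is needed. Openness is equivalent to the following property.

> **(O)** If $\lambda\in M_\Gamma(A\times B)$ has first marginal $\nu$, and $\nu_n\to\nu$ in $M_\Gamma(A)$, then there are $\lambda_n\to\lambda$ in $M_\Gamma(A\times B)$ with first marginals $\nu_n$.

For a p.m.p. action on $(X,\mu)$ and an equivariant map $c:X\to(\mathbb K^b)^\Gamma$, put
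$$|c|=\sum_{i=1}^b\mu\{x:c(x)(1)_i\ne0\}.$$

Let $D:(\mathbb K^a)^\Gamma\to(\mathbb K^b)^\Gamma$ be a continuous equivariant homomorphism, and suppose that $c$ takes values in its image. Given $x$, choose $f$ according to Haar measure on the coset $D^{-1}(c(x))$. Since Γ preserves Haar measure on $\ker D$, the law of $(x,f)$ is invariant. We obtain an extension of $X$ carrying an equivariant map $f$ with $Df=c$. We call $f$ the *Haar lift* of $c$.

**Lemma 2.1.** *Let Γ be companionable. Let $c_n:X_n\to(\mathbb K^b)^\Gamma$ be equivariant maps on p.m.p. actions, whose laws converge to a measure supported on $\operatorname{im}D$. Then there are extensions $Y_n\to X_n$ and equivariant maps $f_n:Y_n\to(\mathbb K^a)^\Gamma$ with $|c_n+Df_n|\to0$.*

*Proof.* Let $c$ have the limiting law, let $f$ be its Haar lift, and let λ be the law of $(c,f)$. By (O), there are $\lambda_n\to\lambda$ whose first marginals are the laws of the $c_n$. Let $Y_n$ be the relatively independent joining of $X_n$ and $\lambda_n$ over this marginal. The event $(c+Df)(1)\neq0$ is clopen and λ-null, so its $\lambda_n$-measure tends to zero. ∎

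## 3. The product of two free groups

Let $S$ consist of the two generators of F₂ and their inverses, and let $T$ be the Cayley tree. The group Γ = F₂×F₂ acts freely on the square complex $T\times T$.

A *signing* assigns ±1 to each unoriented edge. The *curvature* of a square is the product of the signs of its four sides. The *density* of an invariant random signing is the expected proportion of negative edges at a vertex.

**Theorem 3.1.** *Let $0<p<1$. Let σ be a Γ-invariant random signing whose curvatures are independent, each equal to $-1$ with probability $p$. Then σ has density at least $1/1500$.*

The point is that the bound does not depend on $p$.

*Proof.* Let μ be the law of σ. For a standard generator $s$ of Γ, or its inverse, define a unitary on $L^2(\mu)$ by
$$(U_s\xi)(\sigma)=\sigma(\{1,s\})\,\xi(s^{-1}\sigma).$$
Then $U_{s^{-1}}=U_s^*$. Hence
$$A=\tfrac12I+\tfrac18\sum_{s\in S}U_{(s,1)},\qquad B=\tfrac12I+\tfrac18\sum_{s\in S}U_{(1,s)}$$
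are self-adjoint, with spectra in $[0,1]$. Put
$$\delta_1=\langle(I-A)\mathbf1,\mathbf1\rangle,\qquad \delta_2=\langle(I-B)\mathbf1,\mathbf1\rangle.$$
The density of σ is $\delta=(\delta_1+\delta_2)/2$.

**Step 1: mixed moments.** Set $a_{k,l}=\langle A^k\mathbf1,B^l\mathbf1\rangle$. Let $p_k$ be the law after $k$ steps of the simple random walk on F₂ with holding probability $1/2$. For $x,y\in F_2$, define three products of signs:

- $\alpha(x)$, along the geodesic $[1,x]\times\{1\}$;
- $\beta(y)$, along the geodesic $\{1\}\times[1,y]$;
- $W(x,y)$, around the boundary of the rectangle $[1,x]\times[1,y]$.

Thus $W(x,y)$ is the product of the curvatures inside this rectangle. Since backtracking cancels,
$$a_{k,l}=\sum_{x,y}p_k(x)p_l(y)\,\mathbb E_\sigma[\alpha(x)\beta(y)].$$

The product $\alpha(x)\beta(y)$ is taken over the two sides of the rectangle that meet at $(1,1)$. Translation by $(x^{-1},y^{-1})$ carries them to the two sides of $[1,x^{-1}]\times[1,y^{-1}]$ that meet at $(x^{-1},y^{-1})$. Invariance therefore gives
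$$\mathbb E_\sigma[\alpha(x)\beta(y)]=\mathbb E_\sigma[\alpha(x^{-1})\beta(y^{-1})W(x^{-1},y^{-1})].$$

Let $x,x'\sim p_k$ and $y,y'\sim p_l$ be independent of each other and of σ. As the walk is symmetric,
$$a_{k,l}=\mathbb E_\sigma\mathbb E_{x,y}[\alpha(x)\beta(y)W(x,y)].$$
For fixed σ, two applications of Cauchy–Schwarz give the usual box-norm inequality
$$\big|\mathbb E_{x,y}\,\alpha(x)\beta(y)W(x,y)\big|^4\le \mathbb E_{x,x',y,y'}\,W(x,y)W(x',y)W(x,y')W(x',y').$$

In a tree, the edge sets of geodesics satisfy $[1,x]\triangle[1,x']=[x,x']$. So the fourfold product is the product of the curvatures in $[x,x']\times[y,y']$. Put $q=|1-2p|<1$. Jensen's inequality and independence of the curvatures give
$$|a_{k,l}|^4\le\mathbb E_{x,x',y,y'}\,q^{\,d(x,x')\,d(y,y')}.\tag{3.1}$$

**Step 2: a decay rate independent of $p$.** By Kesten's formula [Ke], the transition operator of the walk on $\ell^2(F_2)$ has norm $\rho=\frac12+\frac{\sqrt3}4<1$. Hence $p_{2k}(g)\le\rho^{2k}$ for every $g$.

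The element $x^{-1}x'$ has law $p_{2k}$, and a ball of radius $m$ has at most $5^m$ vertices. Split (3.1) according to whether one of the two distances is at most $m$. For $k,l\ge n$ this gives
$$|a_{k,l}|^4\le2\cdot5^m\rho^{2n}+q^{m^2}.$$
Taking $m=\lceil n^{2/3}\rceil$, we get
$$\sup_{k,l\ge n}|a_{k,l}|\le\rho^{n/2}e^{o(n)}.\tag{3.2}$$
Only the $o(n)$ term depends on $p$.

**Step 3: a polynomial filter.** Let $N=500$ and
$$h_n(t)=\sum_{j=0}^n\binom{Nn}{j}(1-t)^jt^{Nn-j}.$$
For $t\in[0,1]$, this is the probability that a binomial variable with parameters $Nn$ and $1-t$ is at most $n$. By Markov's inequality,
$$0\le1-h_n(t)\le\min\{1,\,N(1-t)\}.\tag{3.3}$$

Every monomial of $h_n$ has degree at least $(N-1)n$. The absolute values of its coefficients sum to at most
$$2^n\sum_{j\le n}\binom{Nn}{j}\le(2eN)^n.$$
Thus (3.2) yields
$$|\langle h_n(A)\mathbf1,h_n(B)\mathbf1\rangle|\le\big((2eN)^4\rho^{N-1}\big)^{n/2}e^{o(n)}\longrightarrow0,\tag{3.4}$$
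because $4\log(1000e)<32$ and $499\log(1/\rho)>34$.

On the other hand, put $u=\mathbf1-h_n(A)\mathbf1$ and $v=\mathbf1-h_n(B)\mathbf1$. By (3.3) and the spectral theorem,
$$\|u\|^2\le\langle u,\mathbf1\rangle\le N\delta_1,\qquad \|v\|^2\le\langle v,\mathbf1\rangle\le N\delta_2.$$
Therefore
$$\langle h_n(A)\mathbf1,h_n(B)\mathbf1\rangle\ge1-N\delta_1-N\delta_2-N\sqrt{\delta_1\delta_2}\ge1-3N\delta.$$
Comparing with (3.4) gives $\delta\ge1/(3N)=1/1500$. ∎

**Corollary 3.2.** *F₂×F₂ is not companionable.*

*Proof.* The cellular cochain complex of $T\times T$ over 𝕂 is
$$\mathbb K^\Gamma\xrightarrow{d_0}(\mathbb K^4)^\Gamma\xrightarrow{d_1}(\mathbb K^4)^\Gamma.$$
Since $T\times T$ is contractible and two-dimensional, $d_1$ is onto and $\ker d_1=\operatorname{im}d_0$.

For $n\ge2$, let $b_n$ be the random 2-cochain with independent values, each nonzero with probability $1/n$. Let $c_n$ be its Haar lift under $d_1$. Along a subsequence, the laws of the $c_n$ converge. The limit is supported on $\ker d_1$, because $|b_n|\to0$.

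If Γ were companionable, Lemma 2.1 would give invariant random cochains $e_n=c_n+d_0f_n$ with $|e_n|\to0$ and $d_1e_n=b_n$. The signings $(-1)^{e_n}$ would contradict Theorem 3.1. ∎

## 4. Kazhdan groups

A *system* is a measure-preserving action of Γ on a σ-finite measure space $X$. Let $L(X)$ be the ring of measurable functions $X\to\mathbb K$ whose supports have finite measure, modulo null sets. Write $|u|$ for the measure of the support of $u$.

Call $X$ *properly infinite* if $L(X)^\Gamma=0$. Equivalently, $X$ has no nonzero invariant integrable real function.

An *extension* is an equivariant measure-preserving map $Y\to X$. Its fibers carry conditional probability measures. An extension of a properly infinite system is properly infinite, because the conditional probability of an invariant set of finite measure is an invariant integrable function.

We will prove the following statement for every $k$, when Γ is Kazhdan and companionable.

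> **$(V_k)$** $H^k(\Gamma,L(X))=0$ for every properly infinite system $X$.

Statement $(V_0)$ holds by definition.

### 4.1. Three lemmas

The first lemma is a standard consequence of property (T); compare [RS].

**Lemma 4.1.** *If Γ is Kazhdan, then $(V_1)$ holds.*

*Proof.* Let $b:\Gamma\to L(X)$ be a cocycle. The formula
$$g*\xi=\tfrac12+(-1)^{b(g)}\big(g\xi-\tfrac12\big)$$
defines an affine isometric action on the real Hilbert space $L^2(X)$. It has a fixed point ξ by the Delorme–Guichardet theorem [BHV, §2.12]. The set $\{\xi=\frac12\}$ is invariant and has finite measure, so it is null. The indicator $u\in L(X)$ of $\{\xi>\frac12\}$ then satisfies $b(g)=u+gu$. ∎

**Lemma 4.2 (descent).** *Assume $(V_0),\dots,(V_k)$. If $Y\to X$ is an extension of a properly infinite system, then $H^{k+1}(\Gamma,L(X))\to H^{k+1}(\Gamma,L(Y))$ is injective.*

*Proof.* For $q\ge0$, let $Y^{[q]}$ be the relatively independent joining of $q+1$ copies of $Y$ over $X$. These systems are properly infinite. Consider the complex of Γ-modules
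$$0\to L(X)\to L(Y^{[0]})\xrightarrow{\partial}L(Y^{[1]})\xrightarrow{\partial}\cdots,$$
where $\partial u(y_0,\dots,y_{q+1})=\sum_iu(y_0,\dots,\widehat{y_i},\dots,y_{q+1})$.

This complex is exact. To see this, choose a measurable $s:X\times[0,1]\to Y$ such that $s(x,\cdot)$ sends Lebesgue measure to the conditional measure over $x$. Given $u\in L(Y^{[q]})$ with $\partial u=0$, define, over the base point $x$,
$$v_r(y_1,\dots,y_q)=u(s(x,r),y_1,\dots,y_q).$$
For $q=0$ this is a function on $X$. By Fubini's theorem, $\int_0^1|v_r|\,dr=|u|$, and $\partial v_r=u$ for almost every $r$. This proves exactness.

Let $K_q$ be the kernel of ∂ on $L(Y^{[q]})$. Then $K_0=L(X)$, and we have exact sequences
$$0\to K_q\to L(Y^{[q]})\to K_{q+1}\to0.$$
By $(V_0)$, $H^0(\Gamma,K_q)=0$ for all $q$. For $1\le j\le k$, statement $(V_j)$ shows that $H^{j-1}(\Gamma,K_{q+1})$ maps onto $H^j(\Gamma,K_q)$. By induction on $j$, we get $H^j(\Gamma,K_q)=0$ for all $q$ and all $j\le k$. The kernel of the map in the lemma is a quotient of $H^k(\Gamma,K_1)=0$. ∎

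The next construction turns sparse sets into sets of finite measure. Let $X_n$ be ergodic p.m.p. actions, let $t_n>0$ tend to zero, and fix a nonprincipal ultrafilter 𝒰 on ℕ. Consider sequences $u=(u_n)$ with $u_n\in L(X_n)$ and $\sup_n|u_n|/t_n<\infty$, and put
$$|u|=\lim_{\mathcal U}|u_n|/t_n.$$
Let $\mathcal L(X_n,t_n)$ be the ring of these sequences modulo those with $|u|=0$. It has the metric $|u+v|$ and an isometric action of Γ.

**Lemma 4.3 (rescaling).** *Let Γ be Kazhdan. Every separable subset of $\mathcal L(X_n,t_n)$ lies in an invariant subring that is equivariantly and isometrically isomorphic to $L(Y)$, for some properly infinite system $Y$.*

*Proof.* The ring $\mathcal L=\mathcal L(X_n,t_n)$ is Boolean, and $|\cdot|$ is additive on disjoint elements. It is complete, being a metric ultraproduct. The closed invariant subring generated by the given subset is thus a separable measure ring. By the point realization theorem for measure algebras, it is $L(Y)$ for a system $Y$.

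It remains to check that $\mathcal L^\Gamma=0$. Apply the spectral gap of property (T) to centered indicator functions. This gives a finite $Q\subset\Gamma$ and $\kappa>0$ such that, in every ergodic p.m.p. action,
$$\sum_{g\in Q}|gu+u|\ge\kappa|u|\qquad\text{whenever }|u|\le\tfrac12.$$
Since $t_n\to0$, the inequality passes to every $u\in\mathcal L$. ∎

### 4.2. Propagation of vanishing

**Theorem 4.4.** *If Γ is Kazhdan and companionable, then Γ is of type $FP_\infty$ over 𝕂, and $(V_k)$ holds for every $k$.*

*Proof.* Put $R=\mathbb K\Gamma$. We prove by induction on $k\ge1$ that $(V_0),\dots,(V_k)$ hold and that there is an exact sequence
$$P_k\to P_{k-1}\to\cdots\to P_0\to\mathbb K\to0$$
with each $P_j$ a finitely generated free $R$-module. For $k=1$, this follows from Lemma 4.1 and the finite generation of Kazhdan groups. Assume it for $k$.

Fix bases of the $P_j$. Put $C^j(X)=\operatorname{Hom}_R(P_j,L(X))$, with coboundary $d$. For $c\in C^j(X)$, let $|c|$ be the sum of $|c(v)|$ over the basis elements $v$. For each $w\in P_j$ there is a constant $C_w$, independent of $X$ and $c$, with $|c(w)|\le C_w|c|$.

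The compact group $P_j^*=\operatorname{Hom}_{\mathbb K}(P_j,\mathbb K)$ is a full shift over a finite alphabet. When $X$ is p.m.p., elements of $C^j(X)$ are the same as equivariant maps $X\to P_j^*$, and $|c|$ agrees with the notation of Section 2.

Enumerate $W=\ker(P_k\to P_{k-1})$ as $w_1,w_2,\dots$. The cocycles in $C^k(X)$ are the cochains vanishing on $W$. Since linear functionals extend from subspaces, the annihilator $W^\perp\subset P_k^*$ equals $dP_{k-1}^*$. For $c\in C^k(X)$, put
$$\|c\|=\inf\{|c+df|:f\in C^{k-1}(X)\}.$$

**Step 1: a linear inequality.** We claim that there is an integer $m\ge1$ such that, for every ergodic p.m.p. action $X$ and every $c\in C^k(X)$,
$$|c|\le\frac1m\quad\Longrightarrow\quad\|c\|\le m\sum_{i\le m}|c(w_i)|.\tag{4.1}$$

Otherwise, take a counterexample $(X_m,c_m)$ for each $m$ and set $t_m=\|c_m\|$. Then
$$0<t_m\le1/m,\qquad\sum_{i\le m}|c_m(w_i)|<t_m/m.$$
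Adding a coboundary changes neither $t_m$ nor the values on $W$, so we may assume $|c_m|\le2t_m$.

The sequence $(c_m)$ now defines a homomorphism $c:P_k\to\mathcal L(X_m,t_m)$ vanishing on $W$. By Lemma 4.3 and $(V_k)$, we have $c=df$ for some $f$. Representing $f$ by $f_m\in C^{k-1}(X_m)$, we obtain
$$\lim_{\mathcal U}|c_m+df_m|/t_m=0.$$
This contradicts the definition of $t_m$.

**Step 2: $W$ is finitely generated.** Let $W_n$ be the submodule generated by $w_1,\dots,w_n$, and let $c_n$ be Haar distributed on $W_n^\perp$. These compact groups decrease to $W^\perp$. So the laws of the $c_n$ converge to Haar measure on $W^\perp=dP_{k-1}^*$.

By Lemma 2.1, on suitable extensions there are cochains $e_n=c_n+df_n$ with $|e_n|\to0$. They agree with $c_n$ on $W$, and in particular vanish on $W_n$.

Let $n\ge m$. By Markov's inequality, the ergodic components on which $|e_n|\le1/m$ have total weight at least $1-m|e_n|$. On almost every such component, (4.1) gives $\|e_n\|=0$. As $|e_n(w)|\le C_w\|e_n\|$ for $w\in W$, the cochain $e_n$ vanishes there on all of $W$. Hence, for large $n$,
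$$\mathbb P(c_n\in W^\perp)\ge1-m|e_n|>\tfrac12.$$
A proper closed subgroup has Haar measure at most $1/2$. Therefore $W_n^\perp=W^\perp$, and $W=W_n$.

Fix such an $n\ge m$. Extend the resolution by $P_{k+1}=R^n$, sending the basis to $w_1,\dots,w_n$. For ergodic p.m.p. actions, (4.1) now gives
$$|c|\le1/m\quad\Longrightarrow\quad\|c\|\le m|dc|.\tag{4.2}$$

**Step 3: Poisson suspension.** To prove $(V_{k+1})$, let $(X,\mu)$ be properly infinite. Let $z\in C^{k+1}(X)$ be a cocycle, meaning that $z$ vanishes on $\ker(P_{k+1}\to P_k)$.

For $t>0$, let $X_t$ be the p.m.p. action given by the Poisson point process on $X$ with intensity $t\mu$. Points are counted with multiplicity.

This action is ergodic. Indeed, $L^2(X)$ has no nonzero finite-dimensional invariant subspace, since an orthonormal basis $(\phi_i)$ of one would give an invariant integrable function $\sum_i|\phi_i|^2$. So no positive tensor power of $L^2(X)$ has a nonzero invariant vector. Ergodicity follows because $L^2(X_t)$ is the symmetric Fock space over $L^2(X,t\mu)$ [LP, Chapter 18].

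For $u\in L(X)$, let $j_tu\in L(X_t)$ be the parity of the number of Poisson points in the support of $u$. The map $j_t$ is linear and equivariant. For fixed $u,v$, as $t\to0$,
$$|j_tu|=\frac{1-e^{-2t|u|}}2=t|u|+O(t^2),\qquad|j_t(uv)+j_t(u)j_t(v)|=O(t^2).\tag{4.3}$$
The second estimate holds because the two functions agree unless the union of the supports contains at least two points.

**Step 4: primitives of size $O(t)$.** Put $z_t=j_t\circ z$. This is a cocycle, so as a map $X_t\to P_{k+1}^*$ it takes values in $dP_k^*$. Let $c_t$ be its Haar lift.

Restrict $t$ to a sequence tending to zero along which the laws of the $c_t$ converge. Since $|dc_t|=|z_t|\to0$, the limit is supported on
$$\ker(d:P_k^*\to P_{k+1}^*)=W^\perp=dP_{k-1}^*.$$
By Lemma 2.1, after passing to extensions and adding coboundaries, we have
$$dc_t=z_t,\qquad|c_t|\to0.$$

Since $X_t$ is ergodic, almost every ergodic component of the extension is itself an extension of $X_t$. For small $t$, choose such a component $Y_t$ on which $dc_t=z_t$ and $|c_t|\le1/m$. By (4.2), adding a further coboundary on $Y_t$ gives
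$$dc_t=z_t,\qquad|c_t|\le m|z_t|+t=O(t).\tag{4.4}$$

**Step 5: return to $X$.** Form $\mathcal L=\mathcal L(Y_t,t)$ along our sequence. By (4.3), the maps $j_t$ induce an equivariant isometric ring embedding $j:L(X)\to\mathcal L$. By (4.4), the $c_t$ define a homomorphism $c:P_k\to\mathcal L$ with $dc=j\circ z$.

By Lemma 4.3, we may regard $j$ and $c$ as taking values in $L(Y)$ for a system $Y$. Let $Y'\subset Y$ be the essential union of the supports of the functions $j(u)$. This set is invariant. By point realization, $j$ is induced by an extension $Y'\to X$.

Restricting $c$ to $Y'$ shows that the class of $z$ vanishes in $H^{k+1}(\Gamma,L(Y'))$. By Lemma 4.2, it vanishes in $H^{k+1}(\Gamma,L(X))$. This proves $(V_{k+1})$ and completes the induction. ∎

### 4.3. Proof of Theorem B

Part 1 is contained in Theorem 4.4. A countable Γ-set $X$ without finite orbits, with counting measure, is a properly infinite system with $L(X)=\mathbb K[X]$. This proves part 2 for countable $X$. The general case follows because any cocycle involves only countably many orbits.

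For part 3 we use a dimension-shifting argument, as in [Kr]. Let $X_j$ be the set of $j$-cells. The augmented cellular chain complex
$$0\to\mathbb K[X_n]\to\cdots\to\mathbb K[X_0]\to\mathbb K\to0$$
is exact. If all orbits of cells are infinite, then each $\mathbb K[X_j]$ has zero cohomology in all degrees. Splitting the complex into short exact sequences shows that the same holds for 𝕂. This contradicts $H^0(\Gamma,\mathbb K)=\mathbb K$.

Finally, let 𝒞 be the class of groups whose companionable Kazhdan subgroups are all finite. It contains the finite groups. Suppose that $G$ acts on a finite-dimensional contractible CW complex with cell stabilizers in 𝒞, and let $\Gamma\le G$ be Kazhdan and companionable. By part 3, a finite-index subgroup of Γ lies in a cell stabilizer. That subgroup is Kazhdan and companionable, hence finite. So Γ is finite and $G\in\mathcal C$. It follows that $\mathbf H\mathfrak F\subset\mathcal C$. ∎

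## 5. Measure embeddings

For a p.m.p. action of Γ on $(Z,\zeta)$ and a compact metrizable space $A$, let $M_\Gamma(Z;A)$ be the set of invariant measures on $Z\times A^\Gamma$ with marginal ζ. Convergence in this set means convergence of the integrals of all functions $u(z)\phi(a)$, where $u\in L^1(\zeta)$ and φ is continuous.

**Lemma 5.1.** *If Γ is companionable, then (O) holds for $M_\Gamma(Z;A\times B)\to M_\Gamma(Z;A)$, for all $Z$ and all compact metrizable $A,B$.*

*Proof.* First let $Z$ be a point, and let $\lambda,\nu,\nu_n$ be as in (O). Fix metrics on $A$ and $B$, and let $\eta>0$. Choose Borel maps $\phi:A\to A$ and $\psi:B\to B$ with finite ranges that move points by at most η. We can choose φ to be continuous almost everywhere for the one-coordinate marginal of ν. Applying these maps coordinatewise, we have $\phi_*\nu_n\to\phi_*\nu$.

By (O) for finite alphabets, there are $\lambda'_n\to(\phi,\psi)_*\lambda$ with first marginals $\phi_*\nu_n$. Joining $\lambda_n'$ with $\nu_n$ over $\phi_*\nu_n$ gives $\lambda_n\in M_\Gamma(A\times B)$ with first marginal $\nu_n$ and $(\phi,\mathrm{id})_*\lambda_n=\lambda'_n$.

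Give $A\times B$ the maximum metric, and give $(A\times B)^\Gamma$ a weighted sum metric of total weight one. The Wasserstein distance from $\lambda_n$ to λ is then at most $2\eta+o(1)$. A diagonal argument as $\eta\to0$ proves (O).

For general $Z$, choose a Borel equivariant embedding $Z\to[0,1]^\Gamma$, and apply the first case to the alphabets $[0,1]\times A$ and $B$. When the marginal ζ is fixed, weak\* convergence agrees with the convergence defined above, because continuous functions are dense in $L^1(\zeta)$. ∎

*Proof of Theorem C.* Let $(\Omega,m)$ witness that Λ measure embeds into the companionable group Γ. Let $D$ be a fundamental domain for Γ, normalized so that $m(D)=1$. Multiplying by $[0,1]$, we may assume that Ω is atomless. We show that the marginal map for Λ is a retract of one for Γ.

Take a Poisson process on $\Omega/\Lambda$ with the quotient measure, and let $z\subset\Omega$ be its preimage. This gives a p.m.p. action of Γ on a space $(Z,\zeta)$ of Λ-invariant countable subsets of Ω, with
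$$\int\#(z\cap D)\,d\zeta(z)=m(D)=1.$$
Enumerate the finite set $z\cap D$ measurably as $\omega_1(z),\omega_2(z),\dots$. A configuration $a\in(A^{\mathbb N})^\Gamma$ determines a labeling $a^z:z\to A$ by
$$a^z\big(\gamma\,\omega_i(\gamma^{-1}z)\big)=a(\gamma)_i.$$
For $\omega\in z$, put
$$\Phi(z,a,\omega)=\big(a^z(\ell^{-1}\omega)\big)_{\ell\in\Lambda}\in A^\Lambda.$$
This map is invariant under the diagonal action of Γ. It is equivariant for the action of Λ on the last variable.

*Induction.* Let $A$ be finite, with a base point. For $\nu\in M_\Lambda(A)$, define $I\nu\in M_\Gamma(Z;A^{\mathbb N})$ as follows. Given $z$, label its Λ-orbits independently, so that $\Phi(z,a,\omega)$ has law ν for each $\omega\in z$. Set the unused coordinates of $a$ equal to the base point. This is well defined because ν is Λ-invariant. For each $z$, the conditional law depends continuously on ν. So $I$ is continuous by dominated convergence.

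*Restriction.* For $\theta\in M_\Gamma(Z;A^{\mathbb N})$, define a probability measure $J\theta$ on $A^\Lambda$ by
$$\int\phi\,dJ\theta=\int\sum_{\omega\in z\cap D}\phi(\Phi(z,a,\omega))\,d\theta(z,a).\tag{5.1}$$
Integrating counting measure on $z$ against θ gives a $(\Gamma\times\Lambda)$-invariant measure on triples $(z,a,\omega)$. The integral of a bounded Γ-invariant function is the same over all Γ-fundamental domains. Comparing the domains $\{\omega\in D\}$ and $\{\omega\in\ell D\}$ shows that $J\theta$ is Λ-invariant.

The map $J$ is continuous. Indeed, let φ depend on finitely many coordinates. There is a countable partition of $Z$ such that, on each piece, the integrand in (5.1) is a fixed continuous function of $a$. The integrand is also bounded by the integrable function $\|\phi\|_\infty\#(z\cap D)$.

We have $JI=\mathrm{id}$. Both $I$ and $J$ commute with the projection $A\times B\to A$, when base points are chosen compatibly.

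Now let $\lambda\in M_\Lambda(A\times B)$ have first marginal ν, and let $\nu_n\to\nu$. Lemma 5.1 gives $\theta_n\to I\lambda$ with marginals $I\nu_n$. Then $J\theta_n\to\lambda$, and $J\theta_n$ has first marginal $\nu_n$. Thus Λ satisfies (O). ∎

## 6. Proofs of Theorem A and Corollary D

*Proof of Theorem A.* Gaboriau and Lyons [GL] proved that, for every nonamenable Γ, the orbit relation ℛ of the Bernoulli action on $[0,1]^\Gamma$ contains the orbits of an essentially free p.m.p. action of F₂.

Give ℛ its usual σ-finite measure. Let Γ act on the first coordinate and F₂ on the second. The diagonal is a fundamental domain for Γ, of measure one. For a fundamental domain for F₂, enumerate Γ and choose in each F₂-orbit the pair $(x,\gamma x)$ with least γ. Hence F₂ measure embeds into Γ.

Taking products, F₂×F₂ measure embeds into Γ₁×Γ₂. Now apply Corollary 3.2 and Theorem C. ∎

*Proof of Corollary D.*

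(1) This follows from Theorem A and the two permanence properties quoted in Section 2.

(2) Free groups are companionable. The group F₂×F₂ is both an extension of free groups and a quotient of a free group.

(3) Dividing $G$ by its maximal compact normal subgroup changes a lattice only by a finite kernel, and so preserves its measure equivalence class. We may thus assume that $G$ is a product of noncompact adjoint simple groups. Each factor has a lattice, which is nonamenable, and all lattices in $G$ are measure equivalent. By Theorems A and C, there is only one factor. Unless it is locally isomorphic to $SO(n,1)$ or $SU(n,1)$, it has property (T) [BHV]. Its lattices are then infinite linear Kazhdan groups, which Theorem B excludes.

(4) The groups $SL_n(\mathbb Z)$ are covered by (3). In $\mathrm{Aut}(F_n)$, the automorphisms $x_3\mapsto ux_3v$ with $u,v\in\langle x_1,x_2\rangle$, fixing the other generators, form a copy of F₂×F₂. In the mapping class group, free subgroups supported on two disjoint one-holed tori generate a copy of F₂×F₂. ∎
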